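\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{theorem}{Theorem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Evolutes of hedgehogs and concurrent normals:\\ ten in dimension five, $n^{o(1)}$ in dimension $n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how many normals of a smooth convex body in $\R^n$ must pass through one point. According to a classical conjecture, the answer is $2n$, as for an ellipsoid.

We prove that a generic smooth convex body in $\R^n$, $n\ge5$, has ten concurrent normal lines. This is the conjectured number for $n=5$, although we do not show that the common point lies inside the body.

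In the opposite direction, no positive power of $n$ is a lower bound: we construct smooth strictly convex bodies in $\R^n$ with at most $n^{o(1)}$ normals through every point of the space. The main step is a construction of hedgehogs whose evolutes have arbitrarily many distinguished sheets, no three of which meet. A bound $o(n)$ holds on an open set of bodies.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Normals of plane curves}\label{plane}

The evolute of a plane curve is the envelope of its normals. It divides the plane into regions according to the number of normals through a point. For an ellipse, this number is four inside the evolute and two outside.

No closed convex curve does better than the ellipse: some point always lies on four normals. One can see this from the work of Arnold, Fuchs, Izmestiev, Tabachnikov and Tsukerman \cite{AFITT}. They consider hedgehogs, the curves defined by arbitrary periodic support functions, and iterate the \emph{evolvent}, which integrates the support function. By Rolle's theorem, this operation does not increase the maximal number of concurrent normals. By \cite[Theorem 2]{AFITT}, the iterations converge in shape to a hypocycloid, generically to the one whose support function is a second harmonic. A hypocycloid has at least four normals through its center. The same limit is used in \cite{AFITT} to prove the 4-vertex theorem.

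Thus, in the plane, the second harmonic has the simplest possible evolute. We ask how much of this principle survives in higher dimensions.

\subsection{Higher dimensions}

A generic second harmonic on $\Sph^{n-1}$ has $2n$ critical points, and a generic ellipsoid has $2n$ normals through its center. The \emph{concurrent normals conjecture} \cite[Problem A3]{CFG} asserts that every convex body in $\R^n$ has an interior point lying on the normals from $2n$ boundary points.

Heil \cite{He1,He2} proved it for $n=3$. Pardon \cite{Pa} proved it for $n=4$ and bodies with $C^{1,1}$ boundary, by showing that a counterexample would retract onto its boundary. For smooth bodies of higher dimension, the published general lower bound known to us is six; under mild assumptions, points with six normals are found on or near almost every normal \cite{MM,GP}. The conjecture holds for centrally symmetric bodies by the Lusternik--Schnirelmann theorem, and every polytope has a point with $2n+2$ normals \cite{NPS}. See \cite{PS} for immersed manifolds and \cite{DE} for a symplectic point of view.

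\subsection{A survey of results}

In Section \ref{prelim} we express the problem in terms of support functions and collect two facts about multiplicities.

Section \ref{lower} contains the lower bound. Let $n\ge5$, and assume that at no point of a smooth, positively curved convex hypersurface do $n-2$ principal curvatures coincide; this condition is open and dense. Then some point of $\R^n$ lies on ten normals, and some interior point lies on eight (Theorem \ref{ten}). For $n=5$ the number ten is sharp. We follow Pardon's strategy, but our retraction takes values in signed sums of points.

Section \ref{models} concerns hedgehogs invariant under a product of $K$ orthogonal groups. Each factor contributes a sheet to the evolute, and the points of this sheet lie on a whole sphere of normals. For an ellipsoid, all $K$ sheets pass through the center. We show that, for every $K$, there are hedgehogs for which no three sheets meet (Theorem \ref{sparse}).

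In Section \ref{breaking} we break the symmetry. Doing this once gives an open set of bodies with $o(n)$ normals through every point (Theorem \ref{open}). It follows that the evolvent has no analog in high dimensions (Corollary \ref{noevolvent}). Iterating, we arrive at the main result (Theorem \ref{main}): \emph{for every $\eps>0$ there is $C_\eps$ such that each $\R^n$ contains a smooth convex body of positive curvature with at most $C_\eps n^\eps$ normals through any point.} So the conjecture is false for large $n$, and it remains false if $2n$ is replaced by any positive power of $n$.

\section{Hedgehogs and their normals}\label{prelim}

\subsection{Support functions}

Throughout, smooth means $C^\infty$. A smooth function $h$ on $\Sph^{n-1}$ is the support function of the \emph{hedgehog} $p\mapsto\nabla h(p)+h(p)p$, see \cite{LLR}. Its normal at $p$ is the line $\nabla h(p)+\R p$. This line passes through $x\in\R^n$ if and only if $p$ is a critical point of
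$$h_x=h-\la x,\cdot\ra.$$
We count normals by their foot points.

\begin{definition}
$N(h)$ is the supremum, over $x\in\R^n$, of the number of critical points of $h_x$.
\end{definition}

For small $\eps>0$, the function $1+\eps h$ is the support function of a smooth convex body of positive curvature, and $N(1+\eps h)=N(h)$. Hence it suffices to construct hedgehogs. The principal radii of curvature at $p$ are the eigenvalues of the Hessian of $h$, shifted by $h(p)$. In particular, the nullity of a degenerate critical point of $h_x$ is the multiplicity of a principal radius. By Sard's theorem, $h_x$ is a Morse function for almost all $x$.

\subsection{Multiplicities}

The \emph{total multiplicity} of a real-analytic function on a sphere is the sum of the Milnor numbers of its real critical points.

\begin{lemma}\label{stable}
Let $H$ have total multiplicity $\mu<\infty$, and let $H_\nu\to H$ in $C^\infty$. Then $H_\nu$ has at most $\mu$ critical points for large $\nu$.
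\end{lemma}

\begin{proof}
Passing to a rapidly convergent subsequence, we may assume that $H_\nu=H(\cdot,1/\nu)$ for a smooth family $H(\cdot,s)$ with $H(\cdot,0)=H$. Near a critical point of $H$, consider the map $(p,s)\mapsto(\partial_pH(p,s),s)$ in local coordinates. Its local algebra is the Milnor algebra. A smooth equidimensional map germ whose local algebra has dimension $\mu_0$ is locally at most $\mu_0$-to-one \cite[Chapter VII, \S2]{GG}.
\end{proof}

\begin{lemma}\label{bezout}
Let $F$ be a polynomial on $\R^m$ of degree less than $2D$, where $m,D\ge2$, and let $R(p)=\sum_i2^{i(D-1)}p_i^{2D}$. For all $\eps\ne0$ and all $x$, the function $F+\eps R-\la x,\cdot\ra$ on $\Sph^{m-1}$ has total multiplicity at most $2(2D-1)^m$.
\end{lemma}

\begin{proof}
Consider the complex solutions $(p,t)$ of the system
$$\nabla F+\eps\nabla R-x=tp,\qquad \sum p_i^2=1.$$
If they are unbounded, there is a limit direction $p\ne0$ with $\sum p_i^2=0$ and with $\nabla R(p)$ proportional to $p$. Then $2^i|p_i|^2$ is the same for all non-zero coordinates, so the first non-zero term of $\sum p_i^2$ outweighs the others. This is a contradiction. A bounded affine variety is finite, and B\'ezout's theorem applies.
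\end{proof}

\section{Ten concurrent normals}\label{lower}

\subsection{Morse inequalities}

Let $q$ be an isolated critical point of a smooth function $g$ on $\Sph^{n-1}$. Put
$$c_i(q)=\dim H_i\big(\{g\le g(q)\},\{g\le g(q)\}\setminus\{q\};\mathbb Q\big),\qquad P_q(t)=\sum c_i(q)t^i.$$
These numbers are finite, and the following facts are classical \cite{GM,Ch}. Below, $W$ and $W_q$ are polynomials with non-negative integer coefficients.

\begin{itemize}
\item[(M1)] If all critical points of $g$ are isolated, then $\sum_qP_q=1+t^{n-1}+(1+t)W$.
\item[(M2)] If $\tilde g$ is sufficiently $C^2$-close to $g$ and has isolated critical points, then the sum of $P_{\tilde q}$ over its critical points $\tilde q$ near $q$ equals $P_q+(1+t)W_q$.
\item[(M3)] Let $q$ have index $i$ and nullity $k$. In suitable coordinates, $g$ is the sum of a non-degenerate quadratic form and a function $g^\circ$ of the $k$ remaining variables, and $P_q$ is $t^i$ times the polynomial of $g^\circ$. Furthermore, $c_0(q)=1$ if $q$ is a local minimum, and $c_0(q)=0$ otherwise.
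\end{itemize}

Let $n\ge5$, and let $B\subset\R^n$ be a convex body such that $h_x$ has at most nine critical points for each $x\in B$. Denote by $w_i(x)$ the coefficients of the polynomial $W$ of $h_x$. By (M2), for $x$ close to $x_0$,
\begin{equation}\label{additive}
W(h_x)=W(h_{x_0})+\sum_qW_q,
\end{equation}
where $q$ runs over the critical points of $h_{x_0}$. Hence each $w_i$ is lower semicontinuous. A Morse function has $2+2\sum w_i$ critical points, and Morse functions $h_x$ are dense. Therefore $\sum_iw_i(x)\le3$ and $\sum_qP_q(1)\le8$ for all $x\in B$.

\subsection{Cycles of critical points}

By a \emph{cycle} we mean a finite integer combination of points of $\Sph^{n-1}$ whose coefficients add up to $1$. In all our families of cycles the sum of the absolute values of the coefficients is bounded, and continuity means weak continuity of measures.

For $i=0,1$, define on the closed set $E_i=\{x\in B:w_i(x)=0\}$
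$$Z_0(x)=\sum_qc_0(q)[q],\qquad Z_1(x)=\sum_q\big(c_0(q)-c_1(q)\big)[q],$$
respectively. The sums are over the critical points of $h_x$.

\begin{lemma}\label{cycle}
$Z_0$ and $Z_1$ form a continuous family of cycles $Z$ on $E=E_0\cup E_1$. Let $(x,q)$ be a limit of pairs $(x_\nu,q_\nu)$ with $x_\nu\in E$ and $q_\nu$ in the support of $Z(x_\nu)$. Then either the critical point $q$ of $g=h_x$ has index $0$, or it has index $1$ and $g^\circ$ has a local minimum at $q$.
\end{lemma}

\begin{proof}
By (M1), $\sum c_0=1+w_0$ and $\sum c_1=w_0+w_1$. Hence $Z_i$ is a cycle on $E_i$, and $Z_0=Z_1$ on $E_0\cap E_1$. If $x\in E_i$ is close to $x_0\in E_i$, then by \eqref{additive} the coefficient of $t^i$ in every $W_q$ vanishes. By (M2), the coefficients of $Z_i(x)$ near $q$ add up to the coefficient of $q$ in $Z_i(x_0)$. This is the continuity.

By (M3), the points $q_\nu$ have index at most $1$, and hence so does $q$. Suppose that $q$ has index $1$. Then $c_0=0$ at all nearby critical points, so for large $\nu$ we have $c_1(q_\nu)>0$ and $x_\nu\in E_1$. Apply (M2) to the perturbation $h_{x_\nu}$ of $h_x$. The constant term of $W_q$ vanishes because $c_0=0$, and its linear term vanishes because $w_1(x_\nu)=0$. Therefore $c_1(q)\ge c_1(q_\nu)>0$, and (M3) completes the proof.
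\end{proof}

\begin{theorem}\label{ten}
Let $n\ge5$, and consider a smooth convex body of positive curvature in $\R^n$ such that no $n-2$ principal curvatures coincide at any boundary point. Then

{\rm (i)} some point of $\R^n$ lies on at least ten normals;

{\rm (ii)} some interior point lies on at least eight normals.
\end{theorem}

\begin{proof}
(i) Assume the contrary. Let $h$ be the support function and $B$ a large ball. For $x\in\partial B$, the function $h_x$ has just two critical points, and its minimum is close to $x/|x|$. So $\partial B\subset E$, and $Z$ restricts to a map $\partial B\to\Sph^{n-1}$ of degree one.

Applying the same construction to $-h_x$, we obtain numbers $w_i'$, a closed set $E'$ and a family $Z'$. For a Morse function, $w_i'=w_{n-2-i}$. If $x\notin E\cup E'$, then a nearby Morse function has $w_0,w_1,w_{n-3},w_{n-2}\ge1$. These four indices are distinct, contradicting $\sum w_i\le3$. Thus $B=E\cup E'$.

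We claim that, for $x\in E\cap E'$, the supports of $Z(x)$ and $Z'(x)$ stay a positive distance apart. Otherwise, by compactness, some critical point $q$ of some $g=h_x$ satisfies the conclusion of Lemma \ref{cycle} for both $g$ and $-g$. Its nullity is at most $n-3$, so its indices for $g$ and $-g$ add up to at least $2$. Hence both are equal to $1$. Then $g^\circ$, a function of $n-3>0$ variables, has both a local minimum and a local maximum at $q$. This is impossible for an isolated critical point.

Write $Z(x)=\sum m_p[p]$ and $Z'(x)=\sum m'_q[q]$. By the claim, the formula
$$\sum_{p,q}m_pm'_q\left[\frac{(1-\theta)p-\theta q}{|(1-\theta)p-\theta q|}\right],\qquad0\le\theta\le1,$$
defines a homotopy over $E\cap E'$ between $Z$ and the antipodal image $\bar Z'$ of $Z'$.

By the Dold--Thom theorem \cite{DT}, the space of cycles is a $K(\Z,n-1)$, and its fundamental class $\kappa$ restricts to a generator of $H^{n-1}(\Sph^{n-1};\Z)$. The \v Cech classes $Z^*\kappa$ on $E$ and $(\bar Z')^*\kappa$ on $E'$ agree on $E\cap E'$. By the Mayer--Vietoris sequence, they are restrictions of a class on $B$, and so they vanish. But $Z^*\kappa$ is non-zero on $\partial B$.

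(ii) Assume that every interior point lies on at most seven normals. Let $B$ be the inner parallel body with support function $h-\eps$, where $\eps$ is small. Now $\sum w_i\le2$, so $B=E_0\cup E'$. Replace $E$ by $E_0\cup\partial B$, and let $Z(x)$ be the point of global minimum of $h_x$. It is unique on this set, hence continuous, and on $\partial B$ it is the Gauss map. It has index $0$, and the rest of the argument is unchanged.
\end{proof}

\begin{remark}
{\rm Symmetric matrices with an eigenvalue of multiplicity at least $n-2$ have codimension $\binom{n-1}2-1$, which exceeds $n-1$ for $n\ge5$. By transversality, the assumption of Theorem \ref{ten} holds on an open dense set of smooth bodies. A generic ellipsoid shows that (i) is sharp for $n=5$.}
\end{remark}

\section{Hedgehogs of revolution}\label{models}

\subsection{Models and their sheets}

Write the points of $\R^n=\R^d\oplus\R^{k_1}\oplus\dots\oplus\R^{k_K}$, where $k_j\ge1$, as $(y,z_1,\dots,z_K)$. We call $\R^{k_j}$ the $j$-th \emph{block} and put $u_j=|z_j|^2/2$. The quotient of $\Sph^{n-1}$ by $O(k_1)\times\dots\times O(k_K)$ is
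$$Q=\Big\{P=(y,u)\in\R^d\times\R^K:\ |y|^2+2\sum u_j=1,\ u_j\ge0\Big\}.$$
Forgetting any one $u_j$ identifies $Q$ with a compact convex set. We write $e_j$ for the basis vectors of $\R^K$.

\begin{definition}
A \emph{model with $K$ blocks} is a smooth function $f(y,u)$ on $\R^d\times\R^K$ whose derivatives $\lambda_j=\partial f/\partial u_j$ satisfy $\lambda_1<\dots<\lambda_K$ on $Q$.
\end{definition}

A model defines a hedgehog for every choice of the sizes $k_j$. Its normals through $x=(x_0,x_1,\dots,x_K)$ are given by the Lagrange equations
\begin{equation}\label{lagrange}
x_0=\nabla_yf-ty,\qquad x_j=(\lambda_j-t)z_j.
\end{equation}
In terms of the invariants $x_0$ and $c_j=|x_j|^2$, the normal at $P$ is the curve
$$\Phi(P,t)=\big(\nabla_yf-ty,\ 2u_1(\lambda_1-t)^2,\dots,2u_K(\lambda_K-t)^2\big).$$
Put $\sigma_j(P)=\Phi(P,\lambda_j(P))$. We call $A_j=\sigma_j(Q)$ the $j$-th \emph{sheet} of the evolute. When $t=\lambda_j$, equations \eqref{lagrange} leave the direction of $z_j$ free.

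\begin{definition}
A model is \emph{sparse} if no three sheets have a common point. It is \emph{simple} if every $\sigma_j$ is an injective immersion of $Q$.
\end{definition}

Sparseness persists under $C^1$-small perturbations of $f$, and simplicity under $C^2$-small ones.

To \emph{detach} coordinates $w$ from block $l$ means to replace $y$ by $(y,w)$ and $f$ by $f(y,u+\frac12|w|^2e_l)$. The new map $\sigma_j$ has the extra component $x_w=(\lambda_l-\lambda_j)w$, and replacing the pair $(x_w,c_l)$ by $c_l+|x_w|^2$ gives back the old map. Hence a sparse model remains sparse. Likewise, if $j\ne l$ and $\sigma_j$ is an injective immersion, then it remains one.

\subsection{Splitting a block}

\begin{theorem}\label{sparse}
For every $K\ge2$, there exists a sparse model with $K$ blocks.
\end{theorem}

The idea is to insert a new block, denoted by $*$, very close to block $1$. Only the triples of sheets $A_1,A_*,A_k$ can then meet. If a coordinate $p$ is detached from block $1$ and a coordinate $q$ from block $k$, then $x_p=0$ on $A_1$ and $x_q=0$ on $A_k$. From the point of view of the intermediate block $*$, the function has a saddle in the $(p,q)$-plane. We push this saddle out of the unit disc by a small, rapidly oscillating term, a corrugation in the spirit of Nash \cite{Na}.

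\begin{proof}
For $K=2$, take $f=u_2$. Given a sparse model with $K$ blocks, we construct one with $K+1$ blocks.

\smallskip
{\it Step 1: general position.} The compact sets $T_k=\sigma_1^{-1}(A_k)$, $2\le k\le K$, are pairwise disjoint, and $u_k=0$ on $T_k$. We may assume that, for all $k\ge2$,

\smallskip
(a) the point $(0,e_1/2)$ does not lie in $T_k$;

(b) $\sigma_1(P)\ne\sigma_k(P)$ for all $P\in Q$.
\smallskip

To achieve (a), detach one coordinate $w_k$ from each block $k\ge2$ and add $\eps u_1\sum w_k$ to $f$. The $w_k$-component of $\sigma_k$ is $\eps u_1$, so it vanishes whenever the component $c_1$ does. On the other hand, $\sigma_1(0,e_1/2)$ has $c_1=0$ and $w_k$-component $\eps/2$.

If (b) fails at $P$, then $y=0$, and $2\lambda_l=\lambda_1+\lambda_k$ for each $l$ with $u_l\ne0$. There is only one such $l$, so $P=(0,e_l/2)$. These finitely many coincidences are removed by adding a small generic linear function of $u$, which preserves (a).

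Let $\pi_k$ be the projection forgetting $c_1$ and $c_k$. The $t$-derivative of $\pi_k\Phi(P,t)$ at $t=\lambda_1$ has components $-y$ and $-4u_l(\lambda_l-\lambda_1)$, $l\ne1,k$. By (a), it does not vanish on $T_k$. Choose disjoint compact neighborhoods $N_k\subset Q$ of the sets $T_k$ on which it does not vanish.

It follows that there is $c>0$ with the following property. For all small $s>0$, if $P\in N_k$, $P'\in Q$ and $|P-P'|\le cs$, then
\begin{gather}
\big|\pi_k\Phi\big(P,(1-s)\lambda_1(P)+s\lambda_k(P)\big)-\pi_k\sigma_1(P')\big|\ge cs,\label{far1}\\
|\sigma_1(P)-\sigma_k(P')|\ge c.\label{fark}
\end{gather}
Indeed, for $P'=P$ the left side of \eqref{far1} is at least a constant times $s$, and $\sigma_1$ is Lipschitz. Inequality \eqref{fark} follows from (b).

\smallskip
{\it Step 2: the new model.} Fix a smooth partition of unity $\theta_2,\dots,\theta_K$ on $\R^{d+K}$ with $\theta_k=1$ near $N_k$, and put $V=\sum\theta_ke_k-e_1$. Fix also $\Gamma>1+\max_Q(\lambda_K-\lambda_1)$.

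Let $s$ be small. Using a cubical grid, choose finitely many smooth functions $\beta_\tau:\R^{d+K}\to[0,1]$, with labels $k(\tau)\in\{2,\dots,K\}$, such that:
\begin{itemize}
\item the support of $\beta_\tau$ meets $N_{k(\tau)}$ and has diameter at most $cs$;
\item the sets $\{\beta_\tau=1\}$ with $k(\tau)=k$ cover $N_k$;
\item the number of supports containing any one point is bounded independently of $s$.
\end{itemize}

For each $\tau$, add two coordinates $p_\tau,q_\tau$ to $y$. Add also a new block $*$, whose invariant is denoted by $v$. Put
\begin{gather*}
P_0=\Big(y,\ u+ve_1+\frac12\sum_\tau\big(p_\tau^2e_1+q_\tau^2e_{k(\tau)}\big)\Big),\qquad P=P_0+sv\,V(P_0),\\
b_\tau=\sqrt{1-s}\,q_\tau-\sqrt s\,p_\tau.
\end{gather*}
On the new quotient space, both $P_0$ and $P$ take values in $Q$. The new model is
$$f'=f(P)-\Gamma\sqrt s\,\eta\sum_\tau\beta_\tau(P)\sin\frac{b_\tau}\eta.$$
Here $\eta>0$ is so small that the gradient of the second term with respect to $P$, with the $b_\tau$ held fixed, has norm at most $s^2$.

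Below, primes refer to the new model, and the constants in $O(\cdot)$ do not depend on $s$. By the chain rule,
\begin{equation}\label{rough}
\nabla_yf'=\nabla_yf(P)+O(s),\qquad\lambda_l'=\lambda_l(P)+O(s),
\end{equation}
and
$$\lambda_*'-\lambda_1'=s\Big(\sum_k\theta_k(P_0)\lambda_k(P)-\lambda_1(P)+O(s^2)\Big).$$
Hence $\lambda_1'<\lambda_*'<\lambda_2'<\dots<\lambda_K'$, and $f'$ is a model. If $P$ is within $cs$ of $N_k$, then $V=e_k-e_1$ near $P_0$. In this case the errors in \eqref{rough} are $O(s^2)$, and
\begin{equation}\label{mix}
\lambda_*'=(1-s)\lambda_1'+s\lambda_k'
\end{equation}
exactly. The new components of $\Phi'$ are
\begin{equation}\label{pq}
\begin{split}
x_{p_\tau}&=(\lambda_1'-t)p_\tau+\Gamma s\,\beta_\tau(P)\cos(b_\tau/\eta),\\
x_{q_\tau}&=(\lambda_{k(\tau)}'-t)q_\tau-\Gamma\sqrt{s(1-s)}\,\beta_\tau(P)\cos(b_\tau/\eta).
\end{split}
\end{equation}

Let $\Pi$ be the map from the target of $\Phi'$ to that of $\Phi$ which keeps $x_0$, adds $c_*$ and all $x_{p_\tau}^2$ to $c_1$, and adds each $x_{q_\tau}^2$ to $c_{k(\tau)}$. Since the supports have bounded overlap, the cosine terms in \eqref{pq} form a vector of norm $O(\sqrt s)$. Therefore
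\begin{equation}\label{close}
\Pi\sigma_l'=\sigma_l(P)+O(\sqrt s),\qquad\Pi\sigma_*'=\sigma_1(P)+O(\sqrt s).
\end{equation}
As $f$ is sparse, for small $s$ the only three sheets of $f'$ that can meet are $A_1',A_*',A_k'$ for some $k\ge2$.

\smallskip
{\it Step 3: the three foot points are far apart.} Suppose that these sheets have a common point $x$. Choose preimages of $x$ under $\sigma_1',\sigma_*',\sigma_k'$, and let $P^1,P^*,P^k$ be the corresponding values of $P$. By \eqref{close},
$$\sigma_1(P^*)=\sigma_k(P^k)+O(\sqrt s).$$
For small $s$ this implies $P^*\in N_k$, and then \eqref{fark} gives $|P^k-P^*|>cs$.

We also have $|P^1-P^*|>cs$. Otherwise both points are within $cs$ of $N_k$, where the functions $\beta_\tau$ with $k(\tau)\ne k$ vanish. The sharper form of \eqref{rough}, together with \eqref{mix}, then yields two expressions for $\pi_k\Pi x$:
$$\pi_k\sigma_1(P^1)+O(s^2)=\pi_k\Phi\big(P^*,(1-s)\lambda_1(P^*)+s\lambda_k(P^*)\big)+O(s^2).$$
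This contradicts \eqref{far1}.

\smallskip
{\it Step 4: the saddle.} Choose $\tau$ with $k(\tau)=k$ and $\beta_\tau(P^*)=1$, and drop this index. By Step 3, $\beta(P^1)=\beta(P^k)=0$. Formulas \eqref{pq} with $t=\lambda_1'$ and with $t=\lambda_k'$ show that $x_p=0$ and $x_q=0$, respectively.

At the remaining preimage, put $\gamma=\lambda_k'-\lambda_1'$, so that $0<\gamma<\Gamma$. By \eqref{mix} and \eqref{pq},
$$\gamma p=\Gamma\cos(b/\eta),\qquad\gamma\sqrt{1-s}\,q=\Gamma\sqrt s\cos(b/\eta).$$
Hence $b=0$, and $p=\Gamma/\gamma>1$. This is impossible on the unit sphere, so $f'$ is sparse.
\end{proof}

\subsection{Making the sheets simple}

For a model $f$, let $f^\flat(y,\zeta)=f(y,\zeta_1^2/2,\dots,\zeta_K^2/2)$ be the function on $\Sph^{d+K-1}$ obtained by taking all blocks one-dimensional.

\begin{proposition}\label{model}
For every $K\ge2$, there are a sparse, simple, polynomial model $f$ with $K$ blocks and a constant $C$ such that $f^\flat_x$ has total multiplicity at most $C$ for all $x$.
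\end{proposition}

\begin{proof}
Start with a sparse model. We make the maps $\sigma_j$ injective immersions one at a time, by detaching coordinates from block $j$ and making a $C^2$-small perturbation. This preserves what has already been achieved.

Use $I=(y,(u_l)_{l\ne j})$ as coordinates on $Q$. Let $\Delta_l(I)=\lambda_l-\lambda_j$, and let $s_l=\pm1$ be its sign. Detach from block $j$ a vector $w=(w_0,(w_l)_{l\ne j})$ of the same size as $I$, and add to $f$ the function
$$\eps\la w,I\ra-\frac{\eps^3}2\sum_{l\ne j}s_lw_l^2.$$
In the coordinates $(I,w)$, the new $\sigma_j$ has the components
$$\eps y,\qquad\eps u_l-\eps^3s_lw_l,\qquad(\nabla_yf-\lambda_jy)(I)+\eps w_0,\qquad2u_lD_l^2,$$
where $D_l=\Delta_l(I)+\eps w_l$ has the sign $s_l$.

Suppose that $(I,w)$ and $(I',w')$ have the same image, and denote differences by dots. The first two components give $\dot y=0$ and $\dot u_l=\eps^2s_l\dot w_l$, so $|\dot I|\le\eps^2|\dot w|$. The third gives $\dot w_0=O(\eps|\dot w|)$. The fourth gives $\dot u_lD_l^2+u_l'(D_l+D_l')\dot D_l=0$, whence
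$$\big(\eps^2D_l^2+\eps u_l'|D_l+D_l'|\big)\,|\dot w_l|\le u_l'|D_l+D_l'|\cdot O(\eps^2|\dot w|).$$
Thus $\dot w_l=O(\eps|\dot w|)$ as well. For small $\eps$ we obtain $\dot w=0$ and $\dot I=0$. The same computation applies to tangent vectors.

Finally, approximate the simple model in $C^2$ by a polynomial, and add to $f^\flat$ a small multiple of the polynomial $R$ of Lemma \ref{bezout}. Since $R$ is even in each variable, the result is again a polynomial model.
\end{proof}

From now on, $f$ and $C$ are as in Proposition \ref{model}. Note that $d$ and $C$ depend on $K$, but not on the sizes of the blocks.

Fix these sizes and an index $j$. Write the points of the sphere as $(Y,z_j)$, and write $x=(X,x_j)$ accordingly. On the sphere, $f=F(Y)$, where the polynomial $F$ is obtained by substituting $u_j=(1-|Y|^2)/2$. We say that block $j$ is \emph{resonant} for $x$ if $x_j=0$ and $X=\nabla F(Y)$ for some $Y$ with $|Y|\le1$.

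\begin{lemma}\label{resonant}
For each $x$, at most two blocks are resonant. For a resonant block, the point $Y$ is unique, and the Hessian of $F$ at $Y$ is non-degenerate.
\end{lemma}

\begin{proof}
The components of $\nabla F$ are $\nabla_yf-\lambda_jy$ and $(\lambda_l-\lambda_j)z_l$, $l\ne j$. So resonance implies that the invariants of $x$ lie in $A_j$, and the first claim follows from sparseness. By simplicity, $X$ determines $P\in Q$, and then $z_l=x_l/(\lambda_l-\lambda_j)$. Likewise, $dX=0$ implies $dP=0$ and then $dz_l=0$.
\end{proof}

\section{Breaking the symmetry}\label{breaking}

\subsection{Quadratic perturbations}

\begin{theorem}\label{open}
Let $\eps>0$. For all sufficiently large $n$, there is a polynomial $h$ on $\Sph^{n-1}$ such that $N(\tilde h)\le\eps n$ for every $\tilde h$ in a $C^\infty$-neighborhood of $h$.
\end{theorem}

\begin{proof}
Take blocks of sizes $k_j\le k=\lceil n/K\rceil$, and let
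$$h=f+\frac\delta2\sum_{j=1}^K\sum_{m=1}^{k_j}m\,z_{j,m}^2.$$
We claim that, for small $\delta>0$, every $h_x$ has total multiplicity at most $4k+3C$. For large $|x|$ there are only two non-degenerate critical points. So it suffices to consider sequences $\delta\to0$, $x\to x_\infty$, and to count the critical points of $h_x$ near those of $f_{x_\infty}$.

Choose a line in each block containing the corresponding component of $x_\infty$. By \eqref{lagrange}, the critical points of $f_{x_\infty}$ with $t\ne\lambda_1,\dots,\lambda_K$ lie on the resulting subsphere $\Sph^{d+K-1}$. Their Hessians are non-degenerate in the normal directions. Hence these points contribute at most $C$.

The other critical points come from the resonant blocks. Near those of block $j$, write $z_m$ and $\xi_m$ for the coordinates of $z_j$ and $x_j$. The Lagrange equations read
$$\nabla F_\delta(Y)-\tau Y=X,\qquad(\delta m-\tau)z_m=\xi_m,\qquad Y\cdot Y+\sum z_m^2=1,$$
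where $F_\delta\to F$ and $\tau$ is near $0$. By Lemma \ref{resonant}, the first equation defines a holomorphic function $Y(\tau)$. Put $U(\tau)=1-Y\cdot Y$.

The multiplicity in question is the number of nearby complex solutions after a generic small change of $x$, so we may assume that all $\xi_m\ne0$. Distinct solutions then give distinct zeros of
$$U(\tau)\prod_m(\delta m-\tau)^2-\sum_m\xi_m^2\prod_{m'\ne m}(\delta m'-\tau)^2.$$
This function tends to $\tau^{2k_j}U_\infty(\tau)$. If $U_\infty$ has a zero of order $r\ge1$ at $0$, then the corresponding critical point for $f^\flat$ is given by $\tau\zeta=0$, $\zeta^2=U_\infty(\tau)$, and has Milnor number $r+2$. Hence $r\le C$. By Hurwitz's theorem, a resonant block contributes at most $2k+C$, and the claim follows.

Now take $K>4/\eps$ and $n$ large. The statement about a neighborhood follows from Lemma \ref{stable}, since only a compact set of points $x$ needs to be considered.
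\end{proof}

In particular, the argument of Section \ref{plane} cannot be extended to high dimensions.

\begin{corollary}\label{noevolvent}
For large $n$, there is no transformation $J$ of smooth functions on $\Sph^{n-1}$ with the following two properties: $N(Jh)\le N(h)$ for all $h$; and, for a dense set of $h$, the iterations $J^mh$ converge in $C^2$, up to scaling and adding affine functions, to a quadratic form with distinct eigenvalues.
\end{corollary}

\begin{proof}
These properties imply that $N(h)\ge2n$ on a dense set.
\end{proof}

\subsection{Flat perturbations}

To do better, we replace the quadratic forms on the blocks by hedgehogs that already have few normals. The property that passes through the induction is the following one.

\begin{definition}
A smooth function $g$ on $\Sph^{k-1}$ is \emph{$N$-tame} if the following holds. Let $\Psi_\nu(a,b)\to a-b$ in $C^\infty$ on compact subsets of $\R^2$, and let $\alpha_\nu\ge0$ and $x_\nu\in\R^k$ satisfy $\alpha_\nu^2+|x_\nu|^2=1$. Then $\Psi_\nu(\alpha_\nu g,\la x_\nu,\cdot\ra)$ has at most $N$ critical points for large $\nu$.
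\end{definition}

Only the values of $\Psi_\nu$ on a fixed square matter. If $g$ is $N$-tame, then $N(g)\le N$. Every function on $\Sph^0$ is $2$-tame. By Lemmas \ref{stable} and \ref{bezout}, every sphere carries an $N$-tame function for some $N$.

Let $\varphi(r)=e^{-1/r}$. Since $\varphi$ is flat at $0$, the function $\varphi(|z|)g(z/|z|)$ extends smoothly to $z=0$.

\begin{proposition}\label{step}
Let $g_j$ be $N$-tame functions on $\Sph^{k_j-1}$, $j=1,\dots,K$. For small $\delta>0$, the function
$$f_\delta=f+\delta\sum_j\varphi(|z_j|)\,g_j(z_j/|z_j|)$$
is $(C+2N)$-tame.
\end{proposition}

Suppose that this fails. Then there is a sequence of functions $H=\Psi(\alpha f_\delta,\la x,\cdot\ra)$, each with more than $C+2N$ critical points, such that $\delta\to0$, $\Psi\to a-b$, and $(\alpha,x)$ converges. We omit the index of the sequence and pass to subsequences freely.

The limit of $\alpha$ is positive, since otherwise $H$ tends to a non-zero linear function. Rescaling $\Psi$ and $x$, we may assume that
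$$H=\Psi(f_\delta,\la x,\cdot\ra),\qquad x\to x_\infty.$$
Write $z_j=r_j\omega_j$ and $x_j=\xi_j\hat x_j$, where $r_j,\xi_j\ge0$ and $\omega_j,\hat x_j$ are unit vectors. Let $M=-\Psi_b/\Psi_a$, so that $M\to1$. At a critical point of $H$ with $r_j>0$, the vector $\omega_j$ is a critical point of
\begin{equation}\label{angular}
\delta\varphi(r_j)g_j-\mu\,\xi_jr_j\la\hat x_j,\cdot\ra,
\end{equation}
where $\mu$ is the value of $M(f_\delta,\la x,\cdot\ra)$ at that point.

Fix $s_0>0$ so that, for all $j$, all $|s|\le4s_0$ and all unit vectors $e$, the function $sg_j-\la e,\cdot\ra$ has exactly two critical points $\pm\Omega_j^\pm(s,e)$. Here $\Omega_j^\pm$ are smooth and $\Omega_j^\pm(0,e)=e$. Call a critical point of $H$ \emph{$j$-special} if
$$\delta\varphi(r_j)>s_0\,\xi_jr_j,$$
and \emph{ordinary} if it is not $j$-special for any $j$. The next two lemmas, combined with Lemma \ref{resonant}, give a contradiction and prove the proposition.

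\begin{lemma}
Eventually, $H$ has at most $C$ ordinary critical points.
\end{lemma}

\begin{proof}
We place all these points on a smooth image of $\Sph^{d+K-1}$. Let $\chi$ be a smooth compactly supported function with $|\chi|\le2s_0$ and $\chi(s)=s$ on $[0,s_0]$. For $|\zeta|\le1$ and $\frac12\le\mu\le2$, put
$$s_j(\zeta)=\frac{\delta\varphi(|\zeta|)}{\xi_j|\zeta|},\qquad\iota_j(\zeta,\mu)=\zeta\,\Omega_j^{\operatorname{sign}\zeta}\Big(\frac{\chi(s_j(\zeta))}\mu,\ \hat x_j\Big).$$
If $\xi_j=0$, put $\iota_j=\zeta\hat x_j$ instead. The map $\iota_j$ is smooth, because $s_j$ is flat at $0$, and $|\iota_j|=|\zeta|$.

We claim that the two functions
$$\delta\varphi(|\zeta|)\,g_j(\iota_j/|\zeta|)\qquad\text{and}\qquad\la x_j,\iota_j\ra-\xi_j\zeta$$
tend to $0$ in $C^\infty$. This is clear if $\xi_j=0$. Otherwise, on each side of $\zeta=0$, both have the form $\delta\varphi(|\zeta|)\,\psi(s_j,\mu,\hat x_j)$; for the second one, $\psi=\pm(\la\hat x_j,\Omega_j^\pm\ra-1)/s$. Here $\psi$ is a fixed smooth function that does not depend on $s$ for large $s$, so all its derivatives with respect to $\log s$ and $\mu$ are bounded. The derivatives of $\log s_j$ do not involve $\delta$ or $\xi_j$, and they are bounded by powers of $1/|\zeta|$. These powers are absorbed by $\varphi$, which proves the claim.

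Let $\iota(y,\zeta,\mu)=(y,\iota_1(\zeta_1,\mu),\dots,\iota_K(\zeta_K,\mu))$. By the claim, $f_\delta\circ\iota$ tends in $C^\infty$ to $f^\flat$, and $\la x,\iota\ra$ tends to a linear function $\ell(y,\zeta)$. Since $M\to1$, the equation
$$\mu=M(f_\delta\circ\iota,\la x,\iota\ra)$$
has a unique solution $\mu(y,\zeta)$, and it tends to $1$ in $C^\infty$.

By \eqref{angular}, every ordinary critical point has the form $\iota(y,\zeta,\mu(y,\zeta))$. The point $(y,\zeta)$ is then critical for the composition of $H$ with this map. The composition tends to $f^\flat-\ell$ in $C^\infty$, and Lemma \ref{stable} applies.
\end{proof}

\begin{lemma}
Suppose that $j$-special critical points exist along a subsequence. Then block $j$ is resonant for $x_\infty$, and eventually there are at most $N$ such points.
\end{lemma}

\begin{proof}
Drop the index $j$ from $r,\omega,\xi,g$. Special points have $r>0$, so we use the coordinates $(Y,\omega)$, with $r=\sqrt{1-|Y|^2}$. Then
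$$H=G\big(Y,\ \delta\varphi(r)g(\omega),\ r\la x_j,\omega\ra\big),$$
where the functions $G(Y,A,B)$ tend to $F(Y)-\la X_\infty,Y\ra+A-B$ in $C^\infty$ on compact sets.

At a special point, $\xi r=O(\delta\varphi(r))$. Hence the last two arguments of $G$, and their $Y$-derivatives, are $O(\delta\varphi(r)r^{-3})$. The equation $\nabla_YH=0$ therefore implies
\begin{equation}\label{almost}
\nabla_YG(Y,0,0)=O(\delta r^5).
\end{equation}
Also $\xi\to0$. Passing to the limit, we see that block $j$ is resonant. By Lemma \ref{resonant}, the $Y$-coordinates of all special points tend to the same point $Y_\infty$, at which the Hessian of $F$ is non-degenerate.

Let $Y_*$ be the critical point of $G(\cdot,0,0)$ near $Y_\infty$, and put $r_*^2=1-|Y_*|^2$. By \eqref{almost}, special points satisfy $|Y-Y_*|=O(\delta r^5)$. Thus $r_*^2=r^2(1+O(\delta r^3))>0$, and
$$|Y-Y_*|=O(\delta r_*^5).$$

Rescale by $Y=Y_*+\rho V$, where $\rho=\delta^{1/4}r_*^3$. At the special points, $V\to0$. On the ball $|V|\le1$, the function $1/r-1/r_*$ and all its $V$-derivatives are $O(\delta^{1/4})$. Hence $r/r_*$ and $\varphi(r)/\varphi(r_*)$ tend to $1$ in $C^\infty$. Put
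$$\kappa=\sqrt{\delta^2\varphi(r_*)^2+\xi^2r_*^2},\qquad\alpha'=\frac{\delta\varphi(r_*)}\kappa,\qquad x'=\frac{r_*x_j}\kappa.$$
Since a special point exists, $\kappa=O(\delta\varphi(r_*))=o(\rho^2)$. We can now write
$$H=\text{const}+\rho^2E(V)+\kappa\,L\big(V,\ \alpha'g(\omega),\ \la x',\omega\ra\big),$$
where
\begin{align*}
E(V)&=\rho^{-2}\big(G(Y,0,0)-G(Y_*,0,0)\big),\\
L(V,a,b)&=\kappa^{-1}\Big(G\Big(Y,\ \kappa a\frac{\varphi(r)}{\varphi(r_*)},\ \kappa b\frac r{r_*}\Big)-G(Y,0,0)\Big).
\end{align*}
In the $C^\infty$ sense, $E$ tends to a non-degenerate quadratic form and $L$ tends to $a-b$.

For $(a,b)$ in a fixed square, the function $V\mapsto\kappa^{-1}\rho^2E(V)+L(V,a,b)$ has a unique critical point $V(a,b)$ in the unit ball, and $V(a,b)\to0$ in $C^\infty$. Let $\Psi'(a,b)$ be the critical value. Then $\Psi'(0,0)=0$, and the gradient of $\Psi'$ is $(L_a,L_b)$, evaluated at $V(a,b)$. Hence $\Psi'\to a-b$ in $C^\infty$.

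The critical points of $H$ with $|V|<1$ correspond bijectively to those of $\Psi'(\alpha'g,\la x',\cdot\ra)$. Since $g$ is $N$-tame, eventually there are at most $N$ of them.
\end{proof}

\subsection{Iterating the construction}

\begin{theorem}\label{main}
For every $\eps>0$, there is a constant $C_\eps$ with the following property. For each $n\ge2$, there exists a convex body in $\R^n$, with $C^\infty$ boundary of positive curvature, such that no point of $\R^n$ lies on more than $C_\eps n^\eps$ of its normals. The body can be chosen arbitrarily $C^\infty$-close to a ball.
\end{theorem}

\begin{proof}
Let $T(n)$ be the least $N$ such that every sphere $\Sph^{k-1}$ with $k\le n$ carries an $N$-tame function. Choose $K\ge2$ with $K^\eps\ge2$, and let $d$ and $C$ be given by Proposition \ref{model}.

If $d+K\le n\le K^{m+1}$, then $n-d$ is a sum of $K$ integers between $1$ and $K^m$. By Proposition \ref{step},
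$$T(K^{m+1})\le\max\big\{T(d+K),\ C+2\,T(K^m)\big\}.$$
Hence $T(K^m)=O(2^m)$, and so $T(n)=O(n^\eps)$. If $h$ is a $T(n)$-tame function on $\Sph^{n-1}$, then $1+\delta h$, with small $\delta>0$, is the support function of the desired body.
\end{proof}

\section{Future directions}

We have not estimated the dimension in which the conjecture first fails, and the constants in Theorem \ref{main} are not explicit. The following questions seem to be the most interesting ones:
\begin{itemize}
\item Is the minimum of $N(h)$ over smooth functions on $\Sph^{n-1}$ bounded as $n\to\infty$?
\item Does every hedgehog in $\R^6$ have twelve concurrent normals?
\item The bodies of Theorem \ref{main} are built from flat functions. Is there an open set of bodies with $n^{o(1)}$ normals through every point?
\end{itemize}

In dimension five, Theorem \ref{ten} falls short of the classical statement in two respects. It is restricted to smooth, positively curved bodies without triple principal curvatures. It also does not show that the point with ten normals is interior: the cycle $Z$ need not reduce to the global minimum on the boundary of the body. It would be interesting to know whether the second restriction is essential.

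\end{document}
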